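\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\St}{\mathbf{S}_t}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1}\quad}{\hfill$\square$\par\medskip}

\begin{document}
\title{Sharp uniqueness and loss of regularity for the Camassa--Holm equation in Besov spaces}
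\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle\noindent\hrulefill

{\bf Abstract:} We study the Camassa--Holm equation on the line below the range of local well-posedness. We first determine all Besov spaces $B^s_{p,r}$ in which finite-energy weak solutions are unique and conserve energy. Both properties hold in $H^s$ if and only if $s\ge7/6$, and in the critical space $B^1_{\infty,r}$ if and only if $r\le2$. In particular, they fail in every H\"older space $C^\alpha$ with $\alpha<1$. We then find the exact loss of derivatives. For data in $H^s$, $1<s\le2$, the conservative solution belongs to $L^2(0,T;H^{s'})$ for all $T$ and all $s'<s_*=\frac{5s-3}{4s-2}$, and $s_*$ is optimal. If $1<s\le3/2$, a generic datum has no weak solution at all in $L^2(0,T;H^{s_*})$, however small $T$ is.

\noindent\hrulefill

\section{Introduction}

This paper deals with the Cauchy problem for the Camassa--Holm (CH) equation
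\begin{equation}\label{0}
\begin{cases}
u_t-u_{xxt}+3uu_x=2u_xu_{xx}+uu_{xxx}, &t>0,\ x\in\R,\\
u(0,x)=u_0(x), &x\in\R.
\end{cases}
\end{equation}

The equation goes back to Fuchssteiner--Fokas \cite{FF} and, as a model of shallow water waves, to Camassa--Holm \cite{CH}. Smooth solutions conserve the energy $\|u\|_{H^1}^2$, but their slope may blow up in finite time \cite{CE}. Global weak solutions in $H^1$ were constructed by Xin--Zhang \cite{XZ}, Bressan--Constantin \cite{BC1,BC2} and Holden--Raynaud \cite{HR}. They are unique once one imposes a local energy law (Bressan--Chen--Zhang \cite{BCZ}) or a dissipation condition (Jamr\'oz \cite{J2}).

Local well-posedness in Besov spaces was developed by Danchin \cite{D1,D2}, and it extends to the critical spaces $B^{1+1/p}_{p,1}$, $p<\infty$ \cite{YYG}. Following the work of Himonas--Kenig \cite{HK} in Sobolev spaces, Li--Yu--Zhu \cite{LYZ} proved that the solution map is not uniformly continuous in $B^s_{p,r}$ for $s>\max\{1+\frac1p,\frac32\}$, $r<\infty$. At lower regularity there is norm inflation: see Byers \cite{By} for $H^s$ with $s<\frac32$, Guo--Liu--Molinet--Yin \cite{GLMY} for $B^{1+1/p}_{p,r}$ with $r>1$, and Guo--Ye--Yin \cite{GYY} for $B^1_{\infty,1}$. For strong ill-posedness of the related Hunter--Saxton equation, see Guelmame--Houamed \cite{GH}.

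Norm inflation leaves two basic questions open in the range $s\le1+\frac1p$. The first is in which spaces a solution is still determined by its initial value. This is tied to the analogue of Onsager's conjecture, which has been studied for the Euler-$\alpha$ equations in \cite{BN,BT}. Liu--Sun \cite{LS} proved energy conservation and uniqueness for the periodic two-component CH system under conditions which, for \eqref{0}, include $u_x\in L^3_{t,x}$; see also the work on CH type equations quoted there. The known obstructions are peakon--antipeakon collisions and travelling waves with $|x|^{2/3}$ cusps \cite{Le1,GG}, and neither is smoother than $C^{2/3}$. The second question is how much regularity is actually lost. The singularities arising from generic smooth data are understood \cite{LZ,KK}, but we know of no sharp result for rough data. We answer the first question in all Besov spaces and the second in all Sobolev spaces.

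To state the results, write \eqref{0} as
\begin{equation}\label{CH}
u_t+uu_x=-P_x,\qquad P=\tfrac12e^{-|x|}*\big(u^2+\tfrac12u_x^2\big).
\end{equation}
We abbreviate $L^m(0,T;X)$ to $L^m_TX$ and $C([0,T];X)$ to $C_TX$.

\begin{definition}
A weak solution on $[0,T]$ is a function $u\in L^\infty_TH^1\cap C_TL^2$ with $u(0)=u_0$ which satisfies \eqref{CH} in distributions. It is conservative if, in addition,
\begin{equation}\label{cons}
(u_x^2)_t+(uu_x^2)_x=2(u^2-P)u_x
\end{equation}
holds in distributions, with initial value $(u_0')^2$.
\end{definition}

For $s\in\R$ and $(p,r)\in[1,\infty]^2$, set $s_p=\max\{1,\frac23+\frac1p\}$ and consider the condition
\begin{equation}\label{U}
s>s_p,\qquad\text{or}\quad s=s_p,\ p<3,\ r<\infty,\qquad\text{or}\quad s=s_p,\ p\ge3,\ r\le2.
\end{equation}

\begin{theorem}\label{th1}
\begin{itemize}
\item[(i)] If \eqref{U} holds, every weak solution in $L^3_TB^s_{p,r}$ has constant energy and coincides with the conservative solution $\St(u_0)$.
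\item[(ii)] If \eqref{U} fails, then for every $u_0\in C_c^\infty(\R)$ there are $T>0$ and a continuum of weak solutions in $C_TH^1\cap L^\infty_TB^s_{p,r}$, each with strictly increasing energy. Except possibly when $p<3$ and $s=s_p$, they belong to $C_TB^s_{p,r}$.
\end{itemize}
\end{theorem}

\begin{remark}
For $s\ge1$, unconditional uniqueness therefore holds in $C_TH^s$ exactly when $s\ge\frac76$. In the H\"older scale the threshold is $1$. Even the zero datum has nonzero solutions in $C_TB^1_{\infty,r}$ for all $r>2$, although such a velocity is log-Lipschitz and has unique particle paths.
\end{remark}

\begin{remark}
Part (i) is an endpoint form of the $L^3$ criterion mentioned above, and the main content is part (ii). The solutions in (ii) gain energy, so we claim nothing about uniqueness under an energy inequality. Their time reversals $-u(T-t,x)$ have slope bounded from above and strictly lose energy. Thus anomalous dissipation occurs whenever \eqref{U} fails.
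\end{remark}

For the second question, define
\[
s_*=\frac{5s-3}{4s-2}\quad\text{if }1<s\le2,\qquad s_*=\frac76\quad\text{if }s\ge2.
\]
Note that $1<s_*<s$, and that $s_*=\frac98$ in the critical case $s=\frac32$.

\begin{theorem}\label{th2}
Let $s>1$.
\begin{itemize}
\item[(i)] For all $R,T>0$ and $\|u_0\|_{H^s}\le R$, the dyadic blocks of the conservative solution satisfy
\[
\|\Delta_j\St(u_0)\|_{L^2([0,T]\times\R)}\le C(s,R,T)\,2^{-js_*}.
\]
The map $u_0\mapsto\St(u_0)$ is continuous from $H^s$ to $L^2_TH^{s'}$ for every $s'<s_*$.
\item[(ii)] For all $N,T>0$ there is $u_0\in H^s$ with $\|u_0\|_{H^1}<N$ such that no weak solution with $\|u\|_{L^\infty_TH^1}\le N$ belongs to $L^2_TH^{s_*}$.
\item[(iii)] If $s\le\frac32$, there is a dense $G_\delta$ set of data $u_0\in H^s$ which have no weak solution in $L^2_TH^{s_*}$ for any $T>0$.
\end{itemize}
\end{theorem}

In particular, for $1<s\le\frac32$ a generic datum in $H^s$ has no local solution in $H^s$. Existence fails in the Besov scale as well.

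\begin{theorem}\label{th3}
Let $1\le p<\infty$ and $1\le r\le\infty$. Assume that $\max\{1,\frac12+\frac1p\}<s<1+\frac1p$, or that $s=1+\frac1p$ and $r>1$. Then some $u_0\in B^s_{p,r}\cap H^1$ has no weak solution in $L^\infty_TB^s_{p,r}$ for any $T>0$.
\end{theorem}

\noindent\textbf{Organization of the paper.} Section 2 fixes notation. Section 3 contains two Lagrangian descriptions and a lemma on Riesz products. Theorem \ref{th1} is proved in Section 4, and Theorems \ref{th2} and \ref{th3} in Section 5. The ideas are as follows.
\begin{itemize}
\item Along a particle path, $u_x=b/a$, where $a^2$ is the Jacobian of the flow and $(a,b)$ solves a linear system. A new particle can be inserted at any time in the state $(0,1)$ without violating \eqref{CH}.
\item Inserting particles at one point produces a cusp, which settles the case $p<3$. For $p\ge3$, we distribute the particles born at time $\theta$ according to a Riesz product $\nu_\theta$. These measures are mutually singular, yet almost uniform on each small scale.
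\item Fractional norms of $u_x$ can be written in terms of the Wronskian of two particles, which is almost conserved, even through wave breaking. This gives Theorem \ref{th2}(i).
\item For optimality we add wave packets $\lambda^{-s}\phi(x)\sin\lambda x$, as in \cite{HK,LYZ}, to a smooth profile. In those papers the profile translates the packet. Here it compresses the wavelength from $\lambda^{-1}$ to $\lambda^{1-2s}$, and we show that no weak solution escapes the resulting loss.
\end{itemize}

\section{Littlewood--Paley analysis}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The Lebesgue measure of $E$ is $|E|$, and $L^{m,r}$ is the Lorentz space. Let $(\Delta_j)_{j\ge-1}$ be the nonhomogeneous dyadic blocks of \cite{BCD}. For $j\ge0$, $\Delta_j$ is the convolution with $2^j\Phi(2^j\cdot)$, where $\Phi$ is an even Schwartz function of mean zero.

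\begin{definition}
The space $B^s_{p,r}$ is the set of tempered distributions on $\R$ for which the norm $\|f\|_{B^s_{p,r}}=\|(2^{js}\|\Delta_jf\|_{L^p})_j\|_{\ell^r}$ is finite. In particular $H^s=B^s_{2,2}$.
\end{definition}

\begin{lemma}[\cite{BCD,Pe}]\label{emb}
We have $B^s_{p,\infty}\hookrightarrow B^{s'}_{p,1}$ for $s'<s$, and $B^s_{p,r}\hookrightarrow B^{s-1/p+1/m}_{m,r}$ for $p\le m$. Moreover $B^0_{3,2}\hookrightarrow L^3$, and $B^{1/p-1/m}_{p,r}\hookrightarrow L^{m,r}$ for $p<m<\infty$.
\end{lemma}

\begin{lemma}[\cite{DL}]\label{comm}
Let $u\in H^1$, $f\in L^2$, and let $f^\ep$ denote a standard mollification. Then $\pa_x(uf^\ep-(uf)^\ep)$ is bounded in $L^1$ by $C\|u_x\|_{L^2}\|f\|_{L^2}$ and tends to $0$ in $L^1$ as $\ep\to0$.
\end{lemma}

For $f\in L^2$ we use the nondecreasing function
\[
G_f(\delta)=\iint_{|x-x'|\le\delta}|f(x)-f(x')|^2\dd x\dd x'.
\]
By Plancherel's theorem, for $0\le\sigma\le1$ and $0<\gamma<1$,
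\begin{equation}\label{G1}
G_f(\delta)\lesssim\delta^{1+2\sigma}\|f\|_{H^\sigma}^2,\qquad \int_0^\infty G_f(\delta)\,\delta^{-2-2\gamma}\dd\delta\lesssim\|f\|_{H^\gamma}^2.
\end{equation}
Since $\Phi$ has mean zero and decays rapidly,
\begin{equation}\label{G2}
\|\Delta_jf\|_{L^2}^2\lesssim\sum_{i\ge0}2^{j-4i}G_f(2^{i-j}),\qquad j\ge0.
\end{equation}
Since $\Phi$ is also even, for bounded $f$, $\alpha>0$ and $j\ge1$ we have
\begin{equation}\label{Z}
\sup_z|f(z+h)+f(z-h)-2f(z)|\lesssim\frac{h}{|\log h|^{\alpha}}\ \text{ for small }h>0\quad\Longrightarrow\quad\|\Delta_jf\|_{L^\infty}\lesssim\frac{2^{-j}}{j^{\alpha}}.
\end{equation}

\section{Preliminaries}

From now on,
\[
q=u_x,\qquad v=u_0',\qquad F=u^2-P.
\]
Let $u$ be a weak solution with $\|u\|_{L^\infty_TH^1}\le N$. By \eqref{CH}, $u$ is Lipschitz in time with values in $L^2$. Hence it is bounded and continuous in $(t,x)$, and weakly continuous in $H^1$. Furthermore
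\begin{equation}\label{q}
q_t+(uq)_x=-P_{xx}=\tfrac12q^2+F,\qquad \|F(t)\|_{L^\infty},\ \|F_x(t)\|_{L^1}\le K:=2N^2.
\end{equation}

\begin{lemma}[\cite{BC1,BCZ}]\label{known}
Every $u_0\in H^1$ has exactly one global conservative solution $\St(u_0)$. It satisfies $\|\St(u_0)\|_{H^1}\le\|u_0\|_{H^1}$, with equality for a.e.\ $t$. If $u_0^n\to u_0$ in $H^1$, then $\St(u_0^n)\to\St(u_0)$ locally uniformly in $(t,x)$.
\end{lemma}

\subsection{Solutions with prescribed birth times}

We modify the construction of \cite{BC1,HR}. The use of the square root of the Jacobian is familiar from the Hunter--Saxton equation \cite{Le2}.

Let $u_0\in H^1$, and let $\nu\ge0$ be a finite measure carried by a Borel set $Z$ with $|Z|=0$. Put $\mu=v^2\dd x+\nu$ and
\[
y_0(\xi)=\sup\{x:\ x+\mu((-\infty,x))<\xi\},\qquad \cN=y_0^{-1}(Z).
\]
The map $y_0$ is nondecreasing and $1$-Lipschitz, it satisfies $|y_0(\xi)-\xi|\le\mu(\R)$, and it pushes $\dd\xi$ forward to $\dd x+\mu$. Set
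\[
(a_0,b_0)=(0,1)\ \text{ on }\cN,\qquad (a_0,b_0)=\frac{(1,v\circ y_0)}{\sqrt{1+(v\circ y_0)^2}}\ \text{ off }\cN.
\]
Then $y_0$ pushes $a_0^2\dd\xi$ to $\dd x$ and $b_0^2\dd\xi$ to $\mu$. In particular $y_0'=a_0^2$ and $(u_0\circ y_0)'=a_0b_0$. Finally, choose a measurable \emph{birth time} $\tau:\R\to[0,1]$ vanishing off $\cN$, and let
\[
\cE(t)=\|u_0\|_{H^1}^2+|\{\xi\in\cN:\tau(\xi)\le t\}|.
\]

\begin{proposition}\label{lag}
There are a global weak solution $u$ with datum $u_0$ and functions $y,\cF,a,b$ of $(t,\xi)$ with the following properties.
\begin{itemize}
\item[(a)] For $t\le T$, $\cF(t)$ is bounded in $W^{1,1}\cap W^{1,\infty}$ in terms of $T$ and $\cE(1)$.
\item[(b)] For $t<\tau(\xi)$ we have $a=b=0$. For $t\ge\tau(\xi)$, $(a,b)$ is the solution of
\begin{equation}\label{ab}
a_t=\tfrac12b,\qquad b_t=\cF a
\end{equation}
which equals $(a_0,b_0)$ at $t=\tau(\xi)$.
\item[(c)] For every $t$, $y(t,\cdot)$ is a Lipschitz map onto $\R$, with $y_\xi=a^2$ and $\pa_\xi[u(t,y)]=ab$. Moreover $q(t,y)=b/a$ a.e.\ on $\{a\ne0\}$, and $\|u(t)\|_{H^1}^2=\cE(t)-\int_{\{a=0\}}b^2\dd\xi$.
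\item[(d)] If $\nu=0$, then $u(t)=\St(u_0)$.
\end{itemize}
\end{proposition}

\begin{pf}
We seek $(y-\xi,U,g)$ in $\mathcal X=W^{1,\infty}\times(H^1\cap W^{1,\infty})\times(L^1\cap L^\infty)$ such that
\begin{equation}\label{sys}
y_t=U,\qquad U_t=-Q,\qquad g_t=2\cF U_\xi,\qquad (y,U,g)|_{t=0}=(y_0,u_0\circ y_0,0).
\end{equation}
Here $H=b_0^2\one_{\{\tau\le t\}}+g$, $w=U^2y_\xi+\frac12H$, $\cF=U^2-\cP$, and
\[
(\cP,Q)(\xi)=\frac12\int_\R\big(1,-\sgn(\xi-\eta)\big)\,e^{-\sgn(\xi-\eta)(y(\xi)-y(\eta))}\,w(\eta)\dd\eta.
\]
On bounded sets of $\mathcal X$ the kernel is $O(e^{-|\xi-\eta|})$, and $w$ is bounded in $L^1\cap L^\infty$. Also $\cP_\xi=Qy_\xi$ and $Q_\xi=\cP y_\xi-w$. By Young's inequality, $\cP$ and $Q$ are Lipschitz maps from bounded sets of $\mathcal X$ to $W^{1,1}\cap W^{1,\infty}$, uniformly in $t$. Picard iteration, with time integrals taken for fixed $\xi$, gives a local solution, which continues as long as it is bounded in $\mathcal X$.

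For a.e.\ $\xi$,
\[
(y_\xi)_t=U_\xi,\qquad (U_\xi)_t=\tfrac12H+\cF y_\xi,\qquad H=b_0^2\one_{\{\tau\le t\}}+2\int_0^t\cF U_\xi\dd t'.
\]
Define $(a,b)$ by (b). Since $a_0=0$ wherever $\tau>0$, the triple $(a^2,ab,b^2)$ solves the same linear problem. Hence $(y_\xi,U_\xi,H)=(a^2,ab,b^2)$.

The identity $(U^2y_\xi+g)_t=(U^3-2\cP U)_\xi$ gives $\int(U^2a^2+b^2)\dd\xi=\cE(t)$. Therefore $U^2\le2\int|Uab|\dd\xi\le\cE$. As $y$ is monotone, also $|\cP|,|Q|\le\cE$. On bounded time intervals we now obtain, in turn, bounds for $y-\xi$, $a$ and $b$ in $L^\infty$, for $g$ and $Q$ in $L^1\cap L^\infty$, and for $U$ and $U_\xi$ in $L^2\cap L^\infty$. So the solution is global and (a) holds.

Since $U_\xi=0$ where $y_\xi=0$, the formula $u(t,y)=U$ defines a function $u$. The map $y$ pushes $a^2\dd\xi$ to $\dd x$ and $ab\dd\xi$ to $u_x$, and it is injective on $\{a\ne0\}$ up to a null set. This proves (c).

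For fixed $\xi$, the zeros of $a$ in $t\ge\tau(\xi)$ are simple. By Fubini's theorem, $\int_{\{a=0\}}b^2\dd\xi=0$ for a.e.\ $t$. At these times $\cP=P\circ y$ and $Q=P_x\circ y$. For $\varphi\in C_c^\infty(\R)$ and a.e.\ $t$, it follows that
\[
\frac{\mathrm d}{\mathrm dt}\int U\varphi(y)y_\xi\dd\xi=\int(-P_x\varphi+u^2\varphi'+uq\varphi)\dd x=-\int(P_x+uq)\varphi\dd x.
\]
Thus $u$ is Lipschitz in time with values in $L^2$ and is a weak solution. If $\nu=0$, differentiating $\int\varphi(t,y)b^2\dd\xi$ in the same way gives \eqref{cons}, and (d) follows from Lemma \ref{known}.
\end{pf}

\subsection{Characteristics of an arbitrary weak solution}

In this subsection $u$ is any weak solution on $[0,T]$, and $K$ is as in \eqref{q}. A characteristic is a solution of $\dot z=u(t,z)$. Characteristics exist forward and backward from every point, and the maximum and minimum of two of them are again characteristics. For any characteristic,
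\[
\frac{\mathrm d}{\mathrm dt}\,\frac1\ep\int_z^{z+\ep}u\dd x=-\frac{(u(t,z+\ep)-u(t,z))^2}{2\ep}-\frac1\ep\int_z^{z+\ep}P_x\dd x.
\]
The first term on the right is bounded in modulus by $\int_z^{z+\ep}q^2\dd x$. Letting $\ep\to0$ gives Dafermos' identity $\ddot z=-P_x(t,z)$ \cite{Da}.

Take two characteristics with $\ell=z_2-z_1>0$. Let $\langle\cdot\rangle$ be the average over $[z_1,z_2]$, and put $\omega=\langle q\rangle=\dot\ell/\ell$. By \eqref{q}, $\ddot\ell=\ell\langle\frac12q^2+F\rangle$. Hence
\begin{equation}\label{om}
\dot\omega=-\tfrac12\omega^2+\langle F\rangle+\tfrac12\langle(q-\omega)^2\rangle,\qquad\text{and so}\qquad \frac{\mathrm d^2}{\mathrm dt^2}\sqrt\ell\ge-\frac K2\sqrt\ell.
\end{equation}

Let $X(t,x)$ be the smallest characteristic with $X(0,x)=x$. It is nondecreasing in $x$. Therefore, for Borel functions $\varphi\ge0$,
\begin{equation}\label{push}
\int\varphi(X(t,x))\,\pa_xX(t,x)\dd x\le\int\varphi(z)\dd z,
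\end{equation}
where $\pa_xX$ is the pointwise derivative. Define $(a,b)(t,x)$ by
\begin{equation}\label{ab2}
a_t=\tfrac12b,\qquad b_t=F(t,X(t,x))\,a,\qquad (a,b)|_{t=0}=(1,v(x)).
\end{equation}
That the slope of any weak solution obeys a Riccati equation along characteristics is due to Jamr\'oz \cite{J1}. We need this up to the breaking time, and give a proof using the maximal function in the manner of \cite{CD}.

\begin{lemma}\label{char}
Let $t_1\in[0,T]$. For a.e.\ $x$ such that $a(\cdot,x)>0$ on $[0,t_1]$, we have $\pa_xX=a^2$ and $q(t_1,X)=b/a$ at $(t_1,x)$.
\end{lemma}

\begin{pf}
The function $k=b/a$ solves $k_t=-\frac12k^2+F(t,X)$. Fix $M\ge\sqrt K$. It suffices to treat the set $E$ of differentiability points of $u_0$ for which $a>0$ and $|k|\le M$ on $[0,t_1]$. Let $\ell_\ep$ and $\omega_\ep$ correspond to the pair $X(\cdot,x)$, $X(\cdot,x+\ep)$. Consider the statement
\begin{center}
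$\mathrm A(t_0)$: along some sequence $\ep\to0$, for a.e.\ $x\in E$, $\omega_\ep\to k$ uniformly on $[0,t_0]$.
\end{center}
Clearly $\mathrm A(0)$ holds. We show that $\mathrm A(t_0)$ implies $\mathrm A(t_0')$, where $t_0'=\min\{t_1,t_0+\frac1{10M}\}$.

For a.e.\ $x\in E$ and small $\ep$ in the sequence, $\omega_\ep\ge-2M$ on $[0,t_0]$. Since $\dot\omega_\ep\ge-\frac12\omega_\ep^2-M^2$, we get $\omega_\ep\ge-3M$ and $\ell_\ep\ge\ep e^{-3MT}$ on $[0,t_0']$. So for each $t\le t_0'$ we have $\pa_xX\ge e^{-3MT}$ a.e.\ on $E$, and \eqref{push} gives
\begin{equation}\label{comp}
\int_E\varphi(X(t,x))\dd x\le e^{3MT}\int\varphi\dd z.
\end{equation}
Apply this to the square of the uncentered maximal function $\mathcal Mq(t,\cdot)$. We find that $\Gamma(x)=\int_0^{t_0'}\mathcal Mq(t,X(t,x))\dd t$ is finite a.e.\ on $E$. As $|\omega_\ep|\le\mathcal Mq(t,X)$, we have $\ep/L\le\ell_\ep\le L\ep$ on $E_L=E\cap\{e^\Gamma\le L\}$. On this set $\langle F\rangle\to F(t,X)$ boundedly, and
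\[
\langle(q-\omega_\ep)^2\rangle\le\frac L\ep\int_0^{L\ep}|q(t,X+z)-q(t,X)|^2\dd z.
\]
By \eqref{comp} and the continuity of translations in $L^2$, the right side tends to $0$ in $L^1([0,t_0']\times E_L)$. Along a diagonal subsequence, \eqref{om} therefore reads $\dot\omega_\ep=-\frac12\omega_\ep^2+F(t,X)+o(1)$ in $L^1(0,t_0')$, for a.e.\ $x\in E$. Gronwall's lemma yields $\mathrm A(t_0')$.

After finitely many steps we reach $\mathrm A(t_1)$. Then $\ell_\ep(t_1)/\ep\to\exp\int_0^{t_1}k\dd t=a^2$. By \eqref{comp}, $X(t_1,x)$ is a Lebesgue point of $q(t_1)$ for a.e.\ $x\in E$, and there $\omega_\ep(t_1)\to q(t_1,X)$.
\end{pf}

\subsection{Technical lemmas}

\begin{lemma}\label{steep}
In the setting of Section 3.2, let $M\ge M_0:=\max\{2000(1+K),3/T\}$ and $-2M\le v(x)\le-M$. Then on $[0,3/M]$ we have $|a|\le3$ and $b\le-\frac34M$, and $\rho=-a/b$ satisfies
\[
\rho(0)=\frac1{|v(x)|},\qquad \Big|\rho_t+\frac12\Big|\le\frac{16K}{M^2}\le\frac1{100}.
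\]
In particular $\rho$ vanishes before time $3/M$, and $\rho(t)>0$ implies $a>0$ on $[0,t]$.
\end{lemma}

\begin{pf}
As long as $|a|\le3$, we have $|b-v|\le9K/M\le\frac1{100}$, hence $|a-1-\frac12tv|<1$. Since $|1+\frac12tv|\le2$, the bound $|a|\le3$ persists. Finally $|\rho|\le4/M$ and $\rho_t=-\frac12+F\rho^2$.
\end{pf}

The next lemma adapts the classical theory of Riesz products \cite[Chapter V]{Zy}. Put
\[
\ep_j=\frac1{10\sqrt{(j+2)\log(j+2)}},\qquad R_n(\theta,x)=\prod_{j=1}^n(1+\theta\ep_j\cos4^jx),\qquad S_n(x)=\sum_{j=1}^n\ep_j\cos4^jx.
\]
Then $\ep_j\le\frac1{10}$, $\sum\ep_j^2=\infty$, and $\sum_{j\le n}\ep_j^2\le C+\log\log n$. Hence, for $\theta\in[0,1]$ and $n\ge3$,
\begin{equation}\label{R}
\frac{e^{\theta S_n}}{\log n}\lesssim R_n\le\min\{e^{\theta S_n},(1.1)^n\}.
\end{equation}

\begin{lemma}\label{riesz}
For $\theta\in[0,1]$, the measures $R_n(\theta,x)\dd x$ converge weakly to an atomless measure $\nu_\theta$ with full support, and $\nu_0=\dd x$. Moreover:
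\begin{itemize}
\item[(a)] For every interval $I\subset[x_0-4^{-n},x_0+4^{-n}]$, the ratio $\Lambda_I(\theta)=\nu_\theta(I)/R_n(\theta,x_0)$ satisfies $\Lambda_I(0)=|I|$ and $|\Lambda_I(\theta)-\Lambda_I(\theta')|\le C\ep_n4^{-n}|\theta-\theta'|$, with $C$ absolute.
\item[(b)] There is a Borel function $\Theta$ such that $\Theta=\theta$ holds $\nu_\theta$-a.e., for every $\theta\in[0,1]$.
\end{itemize}
\end{lemma}

\begin{pf}
Let $\theta$ be complex with $|\theta|\le2$. For $k>n\ge0$,
\[
\frac{R_k}{R_n}-1=\sum_{j=n+1}^k\theta\ep_j\cos(4^jx)\prod_{n<i<j}(1+\theta\ep_i\cos4^ix).
\]
The frequencies of the $j$-th term have modulus at least $\frac234^j$, and its Fourier coefficients have absolute sum at most $2\ep_j(1.2)^{j-n}$. So the sum has a primitive $\Psi_k=O(\ep_n4^{-n})$, which converges uniformly as $k\to\infty$. The case $n=0$ defines the atomless measures $\nu_\theta$.

Next, $|\pa_xR_n/R_n|\lesssim\sum_{j\le n}\ep_j4^j\lesssim\ep_n4^n$. Thus $f=R_n(\theta,\cdot)/R_n(\theta,x_0)$ satisfies $|f-1|+4^{-n}|f'|\lesssim\ep_n$ on $I$. Integration by parts gives
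\[
\frac1{R_n(\theta,x_0)}\int_IR_k\dd x=\int_If(1+\Psi_k')\dd x=|I|+O(\ep_n4^{-n}).
\]
The left side is holomorphic in $\theta$. Cauchy's estimate and the limit $k\to\infty$ prove (a). Full support follows by taking $|I|=4^{-n}$ with $n$ large.

An integer has at most one representation as a sum of distinct powers $4^j$ with signs. Hence, under the probability $\nu_\theta/2\pi$ on a period, the functions $\cos4^jx$ are uncorrelated with means $\theta\ep_j/2$. With $\Sigma_n=\frac12\sum_{j=1}^n\ep_j^2$, the function $S_n/\Sigma_n$ has mean $\theta$ and variance at most $2/\Sigma_n$. Choose $n_k$ with $\Sigma_{n_k}\ge k^2$. Then $\Theta=\limsup_kS_{n_k}/\Sigma_{n_k}$ satisfies (b).
\end{pf}

\section{Uniqueness and non-uniqueness}

We begin with a criterion for conservation, based on the truncation used in \cite{XZ}.

\begin{proposition}\label{flux}
Let $u$ be a weak solution on $[0,T]$, and set $\Pi_\lambda=\lambda\iint_{\{|q|>\lambda\}}q^2\dd x\dd t$.
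\begin{itemize}
\item[(a)] If \eqref{U} holds and $u\in L^3_TB^s_{p,r}$, then $\Pi_\lambda\to0$ as $\lambda\to\infty$.
\item[(b)] If $\Pi_\lambda\to0$, then $u$ has constant energy and $u(t)=\St(u_0)$.
\end{itemize}
\end{proposition}

\begin{pf}
(a) If $p<3$, Lemma \ref{emb} gives $q\in L^3_TL^{3,r_1}$ for some $r_1<\infty$. If $p\ge3$, H\"older's inequality gives $\|q\|_{B^0_{3,2}}\lesssim\|q\|_{L^2}+\|q\|_{B^0_{p,2}}$, so the same holds with $r_1=3$. For $f\in L^{3,r_1}$, the quantity $\lambda^3|\{|f|>\lambda\}|$ is $O(\|f\|_{L^{3,r_1}}^3)$ and tends to $0$. Hence the same is true of $\lambda\int_{\{|f|>\lambda\}}f^2$. Dominated convergence in $t$ proves (a).

(b) Let $\beta(k)=k^2-(|k|-\lambda)_+^2$. Mollify \eqref{q} in $x$, multiply by the bounded function $\beta'(q^\ep)$, and use Lemma \ref{comm}. In the limit,
\[
\beta(q)_t+(u\beta(q))_x=q\beta(q)-\tfrac12q^2\beta'(q)+F\beta'(q)=\lambda q(|q|-\lambda)_++F\beta'(q).
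\]
This holds in integrated form between any two times, because $q^\ep(t)\to q(t)$ in $L^2$ for every $t$. The term $\lambda q(|q|-\lambda)_+$ has $L^1$ norm at most $\Pi_\lambda$. Letting $\lambda\to\infty$, we obtain \eqref{cons} between any two times. In particular
\[
\frac{\mathrm d}{\mathrm dt}\int q^2\dd x=-2\int Pq\dd x=-\frac{\mathrm d}{\mathrm dt}\int u^2\dd x,
\]
and the energy is constant. Continuing $u$ by $\mathbf S_{t-T}(u(T))$ gives a global conservative solution, so Lemma \ref{known} applies.
\end{pf}

We turn to the counterexamples. Fix $u_0\in C_c^\infty$ and $\kappa\in[1,2]$. We apply Proposition \ref{lag} with measures $\nu$ whose mass is bounded independently of $\kappa$. For each $\xi$, let $(\bar a,\bar b)$ be the solution of \eqref{ab} equal to $(1,v\circ y_0)$ at $t=0$. Let $(a^\theta,b^\theta)$ be the solution equal to $(0,1)$ at $t=\theta$. There is $T\in(0,1]$, independent of $\kappa$, such that for $0\le\theta\le t\le T$
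\begin{equation}\label{short}
\bar a\approx1,\qquad |\bar b|\lesssim1,\qquad a^\theta\approx t-\theta,\qquad b^\theta\approx1.
\end{equation}
By Proposition \ref{lag}(a), these functions are uniformly Lipschitz in $(\theta,\xi)$, and $\pa_\xi(\bar a,\bar b)$ is bounded in $L^1$. By Proposition \ref{lag}(c), $q$ is bounded from below. If $\cE$ is continuous and $\cE(0)=\|u_0\|_{H^1}^2$, then (c) also gives $\|u(t)\|_{H^1}^2=\cE(t)$ on $[0,T]$, and hence $u\in C_TH^1$.

\begin{proposition}\label{cusp}
There is a weak solution $u\in C_TH^1\cap L^\infty_TB^{5/3}_{1,\infty}$ with energy $\|u_0\|_{H^1}^2+\kappa t$. It belongs to $C_TB^s_{1,1}$ for all $s<\frac53$.
\end{proposition}

\begin{pf}
Let $\nu$ be the point mass $\kappa$ at the origin and $Z=\{0\}$. Then $\cN$ is an interval $[\xi_0,\xi_0+\kappa]$, on which we set $\tau=(\xi-\xi_0)/\kappa$. This gives the stated energy.

Fix $t\le T$ and $\lambda\ge1$. Let $q_1$ be the restriction of $q(t)$ to the image under $y$ of $\{\xi\in\cN:0<t-\tau<1/\lambda\}$. By \eqref{short}, $\|q_1\|_{L^1}\lesssim\lambda^{-2}$, since this norm is the integral of $|ab|$ over that set. Off $\cN$, the function $q\circ y=\bar b/\bar a$ is bounded and has bounded variation. Where $\xi\in\cN$ and $t-\tau\ge1/\lambda$, the function $q\circ y=b^\tau/a^\tau$ is $O(\lambda)$ and has derivative $O((t-\tau)^{-2})$. So $q-q_1$ has total variation $O(\lambda)$, and
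\[
\|\Delta_jq(t)\|_{L^1}\lesssim\lambda^{-2}+2^{-j}\lambda\lesssim2^{-2j/3}\qquad\text{for }\lambda=2^{j/3},\ j\ge0.
\]
By \eqref{CH}, $u$ is also Lipschitz in time with values in $L^1$. Both assertions follow.
\end{pf}

\begin{proposition}\label{zyg}
There is a weak solution $u\in C_TH^1$ which belongs to $C_TB^1_{\infty,r}$ for every $r>2$. Its energy is $\|u_0\|_{H^1}^2+\kappa e(t)$, where $e$ is strictly increasing and independent of $\kappa$, and $e(0)=0$.
\end{proposition}

\begin{pf}
Let $\chi(x)=(1-|x|)_+$, and take
\[
\nu=\kappa\int_0^1\one_{\{\chi>\theta\}}\nu_\theta\dd\theta,\qquad Z=\{0<\Theta\le1\},\qquad \tau=\Theta\circ y_0\ \text{ on }\cN.
\]
By Lemma \ref{riesz}, $Z$ is a Lebesgue null set carrying $\nu$. The energy has the stated form with $e(t)=\int_0^t\nu_\theta(\{\chi>\theta\})\dd\theta$.

Since $\nu$ has no atoms, $y_0$ is a homeomorphism, and we use $x=y_0(\xi)$ as the label. Fix $t\le T$. For an interval $I$ of labels $x$, let $[y]_I$ and $[u]_I$ be the increments of $y$ and $u(t,y)$ over $I$. By Proposition \ref{lag}(c) and Lemma \ref{riesz}(b),
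\begin{equation}\label{inc}
\begin{aligned}
{}[y]_I&=\int_I\bar a^2\dd x+\kappa\int_0^t\int_{I\cap\{\chi>\theta\}}(a^\theta)^2\dd\nu_\theta\dd\theta,\\
[u]_I&=\int_I\bar a\bar b\dd x+\kappa\int_0^t\int_{I\cap\{\chi>\theta\}}a^\theta b^\theta\dd\nu_\theta\dd\theta.
\end{aligned}
\end{equation}

{\bf Step 1: freezing the coefficients.} Fix $x_0\in\R$ and $n\ge3$, and let $I\subset B=[x_0-4^{-n},x_0+4^{-n}]$. All constants below are independent of $t,x_0,n,I$. Put $t'=\min\{t,\chi(x_0)\}$. Evaluating all functions at $x_0$, define
\[
m_k=\int_0^{t'}(t-\theta)^kR_n\dd\theta,\quad Y_n=\bar a^2+\kappa\int_0^{t'}(a^\theta)^2R_n\dd\theta,\quad V_n=\bar a\bar b+\kappa\int_0^{t'}a^\theta b^\theta R_n\dd\theta.
\]
By \eqref{short}, $Y_n\approx1+m_2$ and $|V_n|\lesssim1+m_1\lesssim(1.1)^n$.

By Lemma \ref{riesz}(a), $\nu_\theta(B)\lesssim d_n:=(1.1/4)^n$. Thus $|y_0^{-1}(B)|\lesssim d_n$, and $\bar a,\bar b,a^\theta,b^\theta,\chi$ oscillate by $O(d_n)$ on $B$. Freezing them at $x_0$ changes \eqref{inc} by $O(d_n^2)$. Next write $|I|=\Lambda_I(0)$ and $\nu_\theta(I)=R_n\Lambda_I(\theta)$, and compare both values of $\Lambda_I$ with $\Lambda_I(t)$. This gives
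\begin{equation}\label{froz}
\begin{aligned}
{}[y]_I&=\Lambda_I(t)Y_n+O\big(\ep_n4^{-n}(t+m_3)+d_n^2\big),\\
[u]_I&=\Lambda_I(t)V_n+O\big(\ep_n4^{-n}(t+m_2)+d_n^2\big).
\end{aligned}
\end{equation}

{\bf Step 2: a moment inequality.} We claim that
\begin{equation}\label{mom}
(1+m_1)(t+m_3)\lesssim(\log n)^2(1+m_2)^2.
\end{equation}
As $t+m_3\le1+m_2$, only $m_1(t+m_3)$ has to be estimated. Let $S=S_n(x_0)$, so that $S\le n$. If $t'S\le1$, then $m_1\lesssim1$ by \eqref{R}, and we are done.

If $t'S>1$, put $w=t-t'+1/S$ and $D=e^{t'S}w^2/S$. By \eqref{R},
\[
m_1\lesssim D/w,\qquad m_3\lesssim Dw,\qquad D\lesssim m_2\log n.
\]
For the last bound, integrate only over $t'-\frac1S\le\theta\le t'-\frac1{2S}$. Since $e^{t'S}\le DS^3\le Dn^3$, we also have $t/w\le1+t'S\lesssim\log n+D$. Therefore $m_1(t+m_3)\lesssim D(\log n+D)$, which proves \eqref{mom}.

{\bf Step 3: second differences.} We have $(1.1)^nd_n^2\lesssim\ep_n4^{-n}$. So \eqref{froz} and \eqref{mom} give
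\begin{equation}\label{aff}
\Big|[u]_I-\frac{V_n}{Y_n}[y]_I\Big|\lesssim\ep_n(\log n)^2h_n,\qquad h_n:=\tfrac12\,4^{-n}Y_n.
\end{equation}
If $I$ is either half of $B$, then \eqref{froz} also gives $[y]_I=4^{-n}Y_n(1+O(\ep_n))\ge h_n$ for $n\ge n_0$, with $n_0$ fixed. Moreover $h_n\gtrsim4^{-n}$, and $\frac15\le h_{n+1}/h_n\le\frac13$ because $0.9\le R_{n+1}/R_n\le1.1$.

Given a small $h>0$, choose $n\ge n_0$ with $h_{n+1}<h\le h_n$. Then $h_n\le5h$ and $n\gtrsim|\log h|$. Let $z$ be the position at time $t$ of the label $x_0$; every $z\in\R$ arises in this way. The points $z\pm h$ are positions of labels $x_\pm\in B$. Apply \eqref{aff} to $[x_-,x_0]$ and to $[x_0,x_+]$, and subtract. For every $0<\alpha<\frac12$ we obtain
\[
|u(t,z+h)+u(t,z-h)-2u(t,z)|\lesssim\ep_n(\log n)^2h\le C_\alpha h|\log h|^{-\alpha}.
\]
By \eqref{Z}, $\sup_t\|\Delta_ju(t)\|_{L^\infty}\lesssim2^{-j}j^{-\alpha}$. Since $u\in C_TL^\infty$, choosing $\alpha>1/r$ shows that $u\in C_TB^1_{\infty,r}$.
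\end{pf}

\begin{pf}[Proof of Theorem \ref{th1}]
Part (i) is Proposition \ref{flux}. Suppose that \eqref{U} fails.

If $p<3$, then either $s<s_p$, or $s=s_p$ and $r=\infty$. Since $B^{5/3}_{1,\infty}\hookrightarrow B^{s_p}_{p,\infty}$, Proposition \ref{cusp} provides the solutions.

If $p\ge3$, then either $s<1$, or $s=1$ and $r>2$. By H\"older's inequality, $H^1\cap B^1_{\infty,r_1}\hookrightarrow B^1_{p,r_1}$ for all $r_1>2$. So Proposition \ref{zyg} provides the solutions.

In both cases, different values of $\kappa$ give different energies.
\end{pf}

\section{Loss of regularity and non-existence}

For Theorem \ref{th2} we put
\[
\sigma=\min\{s-1,1\},\qquad\gamma=s_*-1=\frac{\sigma}{2+4\sigma}.
\]
We first prove the upper bound.

\begin{proposition}\label{up}
If $\|u_0\|_{H^s}\le R$ and $u(t)=\St(u_0)$, then for all $\delta>0$
\[
\int_0^TG_{q(t)}(\delta)\dd t\le C(s,R,T)\,\delta^{1+2\gamma}.
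\]
\end{proposition}

\begin{pf}
By \eqref{G1} and the energy bound, $G_{q(t)}(\delta)\lesssim\delta$, so we may assume that $\delta$ is small. We use Proposition \ref{lag} with $\nu=0$ and $Z=\emptyset$. On $[0,T]$ we have $a^2+b^2\approx1$. Introduce the Wronskian
\[
W(t,\xi,\eta)=b(t,\xi)a(t,\eta)-b(t,\eta)a(t,\xi).
\]
Since $q\circ y=b/a$ and $y_\xi=a^2$, the Jacobians cancel when we change variables, and
\begin{equation}\label{GW}
G_{q(t)}(\delta)\le\iint_{|y(t,\xi)-y(t,\eta)|\le\delta}W^2\dd\xi\dd\eta,
\end{equation}
with equality at $t=0$. By \eqref{ab}, $W_t=(\cF(\xi)-\cF(\eta))a(\xi)a(\eta)$. Hence
\[
|W|\le\overline W:=|W(0,\xi,\eta)|+C\int_0^T|\cF(t,\xi)-\cF(t,\eta)|\dd t.
\]
As $y_0$ is $1$-Lipschitz and $\cF$ is bounded in $H^1$, \eqref{G1} gives
\begin{equation}\label{Wb}
\iint_{|\xi-\eta|\le h}\overline W^2\dd\xi\dd\eta\lesssim G_v(h)+h^3\lesssim h^{1+2\sigma},\qquad0<h\le1.
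\end{equation}

{\bf Step 1: the time spent in compression.} There are $\ep_*>0$ and a set $\Omega$ with $|\Omega|\lesssim1$ such that
\begin{equation}\label{sub}
|\{t\le T:|a(t,\xi)|\le\ep\}|\lesssim\ep\,\one_\Omega(\xi),\qquad 0<\ep\le\ep_*.
\end{equation}
Indeed, for small $\ep_*$, the bound $|a|\le\ep_*$ forces $|b|\ge c>0$. The set $\Omega=\{\sup_t|b|\ge c\}$ has bounded measure, because $\sup_t|b|\le|b_0|+C\int_0^T|\cF|\dd t$ is bounded in $L^2$. Divide $[0,T]$ into boundedly many intervals on which $b$ oscillates by at most $c/2$. On each interval that meets the set in \eqref{sub}, $a_t$ has a fixed sign and $|a_t|\ge c/4$. This proves \eqref{sub}.

Let $\mathfrak t(\xi,h)=|\{t\le T:y(t,\xi+h)-y(t,\xi)\le\delta\}|$. At each such time, $|a|\le\sqrt{2\delta/h}$ on at least half of $[\xi,\xi+h]$. By \eqref{sub} and Fubini's theorem, if $2\delta/h\le\ep_*^2$ then
\begin{equation}\label{tt}
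\sup_\xi\mathfrak t(\xi,h)\lesssim\sqrt{\delta/h},\qquad\int_\R\mathfrak t(\xi,h)\dd\xi\lesssim\sqrt{\delta/h}.
\end{equation}
The first bound is trivially true for the remaining values of $h$.

{\bf Step 2: near and far labels.} Let $h=\delta^{1/(1+2\sigma)}$, so that $2\delta/h\le\ep_*^2$ for small $\delta$. Integrate \eqref{GW} in time. By \eqref{tt}, \eqref{Wb} and a dyadic decomposition, the pairs with $|\xi-\eta|\le h$ contribute at most
\[
C\iint_{|\xi-\eta|\le h}\overline W^2\sqrt{\frac\delta{|\xi-\eta|}}\dd\xi\dd\eta\lesssim\delta^{1/2}h^{1/2+2\sigma}=\delta^{1+2\gamma}.
\]
For $|\xi-\eta|>h$ we use $W^2\lesssim a(\xi)^2+a(\eta)^2$, and by symmetry we keep only $a(\eta)^2$. For fixed $(t,\xi)$, its integral over $\{\eta:|y(\eta)-y(\xi)|\le\delta\}$ is $2\delta$. This set contains a point with $|\xi-\eta|>h$ only if $y(\xi+h)-y(\xi)\le\delta$ or $y(\xi)-y(\xi-h)\le\delta$. So these pairs contribute at most
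\[
C\delta\int_\R\mathfrak t(\xi,h)\dd\xi\lesssim\delta^{3/2}h^{-1/2}=\delta^{1+2\gamma}.
\]
Adding the two contributions completes the proof.
\end{pf}

The matching lower bound holds for every weak solution.

\begin{proposition}\label{low}
Let $u$ be a weak solution on $[0,T]$, and let $M\ge M_0$ be as in Lemma \ref{steep}. Let $0<A\le1$ and $n\ge1/A$. Suppose that there are $n$ non-overlapping closed intervals $J$ of length $h$, on each of which $v$ is continuous and
\[
-2M\le v\le-M,\qquad\osc_Jv\le A,\qquad\iint_{J\times J}|v(x)-v(x')|^2\dd x\dd x'\ge\frac{A^2h^2}{100}.
\]
Then, with $\delta=hA^2$,
\[
\int_0^TG_{q(t)}(\delta)\dd t\ge\frac{nh}{800M^2}\,A\delta.
\]
\end{proposition}

\begin{pf}
We use $X,a,b,\rho$ from Section 3.2 and Lemma \ref{steep}. For $J=[x_1,x_2]$ put $J(t)=[X(t,x_1),X(t,x_2)]$. These intervals do not overlap, so $\sum_J\osc_{J(t)}F(t)\le K$ by \eqref{q}. Hence at least $n/2$ of the intervals satisfy
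\[
\int_0^{3/M}\osc_{J(t)}F(t)\dd t\le\frac{6K}{Mn}\le\frac{6KA}M.
\]
Fix such a $J$. For $x,x'\in J$ and $t\le3/M$, the Wronskian $W=b(x)a(x')-b(x')a(x)$ satisfies $|W_t|\le9\osc_{J(t)}F$. Thus $|W-(v(x)-v(x'))|\le A/20$, and consequently
\begin{equation}\label{WJ}
\iint_{J\times J}W^2\ge\frac{A^2h^2}{400},\qquad|\rho(t,x)-\rho(t,x')|=\frac{|W|}{|b(x)b(x')|}\le4\alpha,\qquad\alpha:=\frac A{M^2}.
\end{equation}
By Lemma \ref{steep}, the times $t\le3/M$ with $5\alpha\le\rho(t,x_1)\le6\alpha$ form an interval of length at least $\alpha$, contained in $[\frac1{2M},\frac3M]$. Fix such a time $t$. Then $\alpha\le\rho\le10\alpha$ on $J$. By Lemma \ref{char}, for a.e.\ $x\in J$,
\begin{equation}\label{kk}
\pa_xX=a^2,\qquad q(t,X)=k:=\frac ba\le-\frac{M^2}{10A}.
\end{equation}
It suffices to show that
\begin{equation}\label{GJ}
G_J:=\int_{J(t)}\int_{|z'-z|\le\delta}|q(t,z)-q(t,z')|^2\dd z'\dd z\ge\frac{A^2h^2}{400}.
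\end{equation}
Indeed, integrating over these times and summing over the $n/2$ intervals then gives the result.

{\bf Case $|J(t)|\le\delta$.} By \eqref{push} and \eqref{kk}, $G_J\ge\iint_{J\times J}W^2$. So \eqref{GJ} follows from \eqref{WJ}.

{\bf Case $|J(t)|>\delta$.} Let $[z_1,z_2]\subset J(t)$ be any interval of length $\delta$, and let $\omega$ be the mean of $q(t)$ over it. We claim that $\omega\ge-8M/A$.

Assume that $\omega<0$. Continue $z_1$ and $z_2$ backward as characteristics. By taking maxima and minima, we can keep them inside $J(\cdot)$. Let $w(t')$ be the square root of their distance at time $t-t'$. Then $w(0)=\sqrt\delta$ and $w'(0)=\frac12|\omega|\sqrt\delta$. By \eqref{om}, $w''\ge-k_0^2w$ as long as $w>0$, where $k_0=\sqrt{K/2}$. Since $k_0t\le1$, Duhamel's formula gives
\[
w(t')\ge w(0)\cos k_0t'+w'(0)\frac{\sin k_0t'}{k_0}.
\]
In particular $w$ stays positive up to $t'=t$. Therefore $\sqrt h\ge w(t)\ge\frac t2w'(0)\ge|\omega|\sqrt\delta/(8M)$, which proves the claim.

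Each point $X(t,x)$ with $x\in J$ lies in such an interval $[z_1,z_2]$. By the claim and \eqref{kk}, $\omega-k\ge|k|/2$. Jensen's inequality shows that the inner integral in \eqref{GJ} is at least $\delta k^2/4$ at $z=X(t,x)$. By \eqref{push},
\[
G_J\ge\frac\delta4\int_Jk^2a^2\dd x=\frac\delta4\int_Jb^2\dd x\ge\frac{M^2}8A^2h^2.
\]
This proves \eqref{GJ} in the second case.
\end{pf}

\begin{pf}[Proof of Theorem \ref{th2}]
The estimate in (i) follows from Proposition \ref{up}, \eqref{G2} and the energy bound. It shows that bounded sets of $H^s$ are mapped to bounded sets of $L^2_TH^{s'}$ for all $s'<s_*$. Let $u_0^n\to u_0$ in $H^s$. By Lemma \ref{known}, for a.e.\ $t$ the functions $\St(u^n_0)$ converge to $\St(u_0)$ weakly in $H^1$, and their norms converge too. So they converge in $L^2_TH^1$ and, by interpolation, in $L^2_TH^{s'}$. This proves (i).

Now fix $N,T>0$, and take $M=M_0$ with $K=2N^2$. Let $u$ be a weak solution with $\|u\|_{L^\infty_TH^1}\le N$. Suppose that Proposition \ref{low} applies with several sets of parameters $(n_i,h_i,A_i)$, where $n_ih_i\ge c_0>0$ and the numbers $\delta_i=h_iA_i^2$ satisfy $2\delta_{i+1}\le\delta_i$. Restricting the integral in \eqref{G1} to the intervals $[\delta_i,2\delta_i]$ gives
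\begin{equation}\label{sum}
\|u\|_{L^2_TH^{s_*}}^2\ge c(s,M,c_0)\sum_iA_i\delta_i^{-2\gamma}.
\end{equation}

{\bf Case $s\ge2$.} Choose $u_0\in C_c^\infty$ such that $v$ is affine on an interval $I$ and runs there from $-2M$ to $-M$. Replacing $u_0$ by $\ell u_0(\cdot/\ell)$ with $\ell$ small, we may assume that $\|u_0\|_{H^1}<N$. For large $i$, divide $I$ into $n_i=2^i$ equal parts and take $A_i=M2^{-i}$. The double integral in Proposition \ref{low} equals $A_i^2h_i^2/6$, so the proposition applies. Since $\gamma=\frac16$, all terms of the series in \eqref{sum} are equal. The series diverges, which proves (ii).

{\bf Case $1<s<2$.} Let $\mathcal K(N,T,L)$ be the set of $u_0\in H^s$ which have a weak solution with $\|u\|_{L^\infty_TH^1}\le N$ and $\|u\|_{L^2_TH^{s_*}}\le L$. This set is closed. Indeed, a sequence of such solutions is uniformly Lipschitz in time with values in $L^2$. A subsequence converges locally uniformly and, since $s_*>1$, in $L^2_TH^1_{\rm loc}$. The energy bound and the decay of $e^{-|x|}$ then allow us to pass to the limit in \eqref{CH}.

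We claim that no $g\in C_c^\infty$ with $\min g'<-M$ is an interior point of $\mathcal K(N,T,L)$. Choose a compact interval $I$ on which $-2M<g'<-M$, and $\phi\in C_c^\infty$ equal to $1$ near $I$. For $\eta>0$, $m\in\mathbb N$ and $\ep=\eta/m$, set
\[
u_0=g+\ep\sum_{i=1}^m\lambda^{-is}\phi(x)\sin(\lambda^ix).
\]
Then $\|u_0-g\|_{H^s}\le C\eta$, uniformly in $m$ and $\lambda\ge1$. On $I$ we have $v=g'+\ep\sum_i\lambda^{-i\sigma}\cos\lambda^ix$. Take
\[
h_i=2\pi\lambda^{-i},\qquad n_i=\lfloor|I|/h_i\rfloor,\qquad A_i=3\ep\lambda^{-i\sigma}.
\]
On a subinterval of $I$ of length $h_i$, the $i$-th wave has oscillation $\frac23A_i$, and its double integral is $A_i^2h_i^2/9$. Since $0<\sigma<1$, the other terms of $v$ have oscillation
\[
O\Big(\lambda^{-i}+\sum_{j<i}\lambda^{j(1-\sigma)-i}+\sum_{j>i}\lambda^{-j\sigma}\Big)=o(A_i)\qquad\text{as }\lambda\to\infty.
\]
Also $A_i\to0$ and $n_iA_i\to\infty$. So for $\lambda$ large, depending on $m$ and $\eta$, Proposition \ref{low} applies for every $i\le m$, with $c_0=|I|/2$. Because $2\gamma(1+2\sigma)=\sigma$, we have $A_i\delta_i^{-2\gamma}\approx\ep^{1-4\gamma}$. By \eqref{sum},
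\[
\|u\|_{L^2_TH^{s_*}}^2\gtrsim m\,\ep^{1-4\gamma}=\eta^{1-4\gamma}m^{4\gamma}.
\]
For large $m$ this forces $u_0\notin\mathcal K(N,T,L)$. As $\eta$ is arbitrary, the claim follows.

If $s\le\frac32$, the functional $g\mapsto g'(0)$ is unbounded for the $H^s$ norm, so the functions $g$ in the claim are dense in $H^s$. Thus each set $\mathcal K(N,1/N,N)$, $N\in\mathbb N$, is closed and nowhere dense. Baire's theorem gives (iii), and hence (ii).

If $\frac32<s<2$, the set $\{u_0\in H^s:\|u_0\|_{H^1}<N,\ \inf u_0'<-M\}$ is open and nonempty, and the functions $g$ in the claim are dense in it. By Baire's theorem it is not covered by the sets $\mathcal K(N,T,L)$, $L\in\mathbb N$. This proves (ii).
\end{pf}

\begin{pf}[Proof of Theorem \ref{th3}]
{\bf Case $s=1+\frac1p$, $r>1$.} Let $\psi$ be a real Schwartz function with spectrum in an annulus and $\psi'(0)=-1$. Put $u_0=\sum_{j\ge1}j^{-1}2^{-j}\psi(2^jx)$. Then $u_0\in B^s_{p,r}\cap H^1$. Its derivative $v$ is continuous away from $0$, and
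\[
v(x)=-\sum_{2^j|x|\le1}j^{-1}+O(1)\to-\infty\qquad\text{as }x\to0.
\]
Let $u$ be any weak solution on $[0,T]$. For large $M\ge M_0$ there is an interval $J$ on which $-2M\le v\le-M$. If $\lambda>2M$, Lemma \ref{steep} shows that each $x\in J$ spends a time at least $1/\lambda$ in $\{0<\rho<1/\lambda\}$. By Lemma \ref{char} and \eqref{push},
\[
\Pi_\lambda\ge\lambda\int_J\int_0^{3/M}\one_{\{0<\rho<1/\lambda\}}\,b^2\dd t\dd x\ge\tfrac12M^2|J|.
\]
Since $s>s_p$, Proposition \ref{flux}(a) shows that $u\notin L^3_TB^s_{p,r}$.

{\bf Case $s<1+\frac1p$.} Define $m$ by $\frac1m=1+\frac1p-s$, so that $\max\{2,p\}<m<\infty$. Take $\psi\in C_c^\infty((-1,2))$ with $\psi'=-1$ on $[0,1]$, and set
\[
u_0=\sum_{j\ge1}M_j\ell_j\,\psi\Big(\frac{x-3j}{\ell_j}\Big),\qquad M_j=2^j,\qquad M_j\ell_j^{1/m}=j^{-2}.
\]
By scaling, the $j$-th term is $O(j^{-2})$ in $B^s_{p,r}\cap H^1$.

Let $u$ be any weak solution on $[0,T]$, and let $M=M_j\ge M_0$. We have $v=-M$ on an interval $J$ of length $\ell_j$. There, Lemma \ref{steep} gives $|\rho-(\frac1M-\frac t2)|\le48KM^{-3}$. Hence $KM^{-3}\le\rho\le100KM^{-3}$ on $J$ for an interval of times. At these times, by Lemma \ref{char} and \eqref{push}, $|q|\ge M^3/(100K)$ on a set of measure at least $\int_J\rho^2b^2\dd x\ge\frac12K^2M^{-4}\ell_j$. Therefore
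\[
\|q\|_{L^\infty_TL^{m,\infty}}\gtrsim M_j^{3-4/m}\ell_j^{1/m}=j^{-2}\,2^{j(2-4/m)}\to\infty.
\]
By Lemma \ref{emb}, $u\notin L^\infty_TB^s_{p,r}$.
\end{pf}

\end{document}
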